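\documentclass{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jo}{\langle \omega \rangle}

\allowdisplaybreaks
\begin{document}

\title[Instability of the Schwarzschild Singularity]{Scattering and Nonlinear Instability for the Schwarzschild Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

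\begin{abstract}
We determine how the Schwarzschild singularity breaks up under an arbitrary smooth one-parameter family of vacuum perturbations, with no symmetry assumed.
For a perturbation of size $\eps$, the geometry at radius $r \sim \eps$ converges, after rescaling, to a planar Taub--NUT spacetime whose NUT parameter $n$ is a function on the former singularity.
Wherever $n \neq 0$, the Kasner regime comes to an end and the Kretschmann scalar changes sign.
If $n$ vanishes on a patch, then either the same transition occurs at a smaller scale $r \sim \eps^p$, or the Schwarzschild geometry persists down to every power of $\eps$.

We also compute $n$ from the radiation that enters the black hole, by establishing a scattering isomorphism between the event horizon and the singularity for fields of spin $0$, $1$ and $2$.
As a consequence, every nonzero odd-parity gravitational wave that falls in from one exterior region destabilizes the singularity.
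\end{abstract}

\maketitle

\section{Introduction} \label{sec.intro}

This article concerns vacuum perturbations of the interior of the Schwarzschild black hole,
\begin{equation}
\label{eq.schw} g = - D^{-1} dr^2 + D \, dy^2 + r^2 ( d \theta^2 + \sin^2 \theta \, d \varphi^2 ) \text{,} \qquad D := r^{-1} - 1 \text{,} \quad 0 < r < 1 \text{,}
\end{equation}
near its singular boundary $\mc{S} := \R_y \times \Sph^2$ at $r = 0$.
(The mass is normalized to $\frac{1}{2}$, and $y$ is the usual Killing coordinate, which is spacelike here.)
We answer two questions:
\begin{itemize}
\item The \emph{instability} problem: given any smooth curve of vacuum spacetimes through \eqref{eq.schw}, at what scale does it part from the Schwarzschild geometry, and what does it look like there?

\item The \emph{scattering} problem: how can the answer be read off from the radiation that crosses the event horizon?
\end{itemize}

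\subsection{Background and Motivations}

We start from two explicit families of solutions.

\subsubsection{Model Solutions}

A convenient diagnostic is the complex curvature invariant
\begin{equation}
\label{eq.I} \mc{I} := R_{ \alpha \beta \mu \nu } R^{ \alpha \beta \mu \nu } + i \, {}^\ast\! R_{ \alpha \beta \mu \nu } R^{ \alpha \beta \mu \nu } \text{,}
\end{equation}
whose real and imaginary parts are the Kretschmann and Pontryagin scalars.
For \eqref{eq.schw}, it equals $12 r^{-6}$.
For the Kerr metric with rotation parameter $\eps$, it equals $12 ( r \pm i \eps \cos \theta )^{-6}$.
Thus, away from the equator, a small rotation halts the growth of curvature at $r \sim \eps$.

The second family consists of the \emph{planar Taub--NUT metrics} \cite{taub}: for $n \in \R$ and $\rho > 0$,
\begin{align}
\label{eq.nut} g^{ [n] } &:= - \mf{a}^{-2} d \rho^2 + \mf{a}^2 ( dx^1 + 2 n x^2 dx^3 )^2 + \mf{b}^2 [ ( dx^2 )^2 + ( dx^3 )^2 ] \text{,} \\
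\notag \mf{b}^2 &:= \rho^2 + n^2 \text{,} \qquad \mf{a}^2 := \rho \, \mf{b}^{-2} \text{.}
\end{align}
These are Ricci-flat, and with a suitable convention for the orientation, which we now fix,
\begin{equation}
\label{eq.nut_I} \mc{I} [ g^{ [n] } ] = 12 ( \rho + i n )^{-6} \text{.}
\end{equation}
The metric $g^{ [0] }$ is the Kasner solution with exponents $( -\frac{1}{3}, \frac{2}{3}, \frac{2}{3} )$, which is the leading part of \eqref{eq.schw} at $r = 0$.
For $n \neq 0$, the metric is of Bianchi type II.
It passes from these exponents, as $\rho \nearrow \infty$, to the flat exponents $( 1, 0, 0 )$ at a Cauchy horizon $\rho = 0$.

\subsubsection{The Nonlinear Problem}

The heuristics of Lifshitz and Khalatnikov \cite{lk} and of Belinskii, Khalatnikov and Lifshitz \cite{bkl} predict that vacuum Kasner singularities are unstable, and that the instability takes the form of a Bianchi II ``bounce".
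For the Schwarzschild singularity, the rigorous results point mostly in the other direction.
Fournodavlos \cite{fou} constructed non-symmetric spacetimes with a Schwarzschild-type singularity by solving backward from it.
Alexakis and Fournodavlos \cite{af} proved that a spacelike singularity persists under \emph{polarized axisymmetric} perturbations, and they noted that the Kerr family rules out such a theorem in general.

The Kerr family, however, accounts for only finitely many directions, and it carries no radiation.
To our knowledge, it has remained open what a general perturbation does to the singularity, and in particular whether gravitational waves without angular momentum can destroy it.
The theory of Kerr interiors \cite{dl, gur, ls} does not apply, as it requires the perturbation to be small relative to the rotation.

In cosmological settings, Li \cite{li_gowdy, li_surface} proved that bounces occur in inhomogeneous symmetry classes, and Petersen \cite{pet} established the linear instability of Kasner spacetimes without symmetry.
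Oscillatory singularities are also the subject of the very recent preprint \cite{bklc}.
We claim no priority for the existence of bounces.
Our question is what an arbitrarily \emph{prescribed} perturbation of a black hole does.

\subsubsection{The Linear Problem}

Fields inside the Schwarzschild black hole were studied formally by Doroshkevich and Novikov \cite{dn}.
For the scalar wave equation, Fournodavlos and Sbierski \cite{fsb} derived full expansions at $r = 0$ and a bijection between smooth data on an interior slice and on $\mc{S}$, with a loss of derivatives in both directions.
Lossless scattering theories are known between the two horizons of Reissner--Nordstr\"om, by Kehle and Shlapentokh-Rothman \cite{ksr}, and on Kasner spacetimes, by Li \cite{li_scat} and by Sabitbek and Shao \cite{ss}.
We know of no such theory from the Schwarzschild event horizon to the singularity.

\subsection{The Main Results}

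We first describe the class of perturbations.

\subsubsection{Setting and Assumptions}

\begin{assumption} \label{ass.main}
Let $\Sigma$ be a spacelike Cauchy hypersurface of the Kruskal spacetime.
We are given solutions of the vacuum constraint equations on $\Sigma$ that are jointly smooth in the point and in a parameter $\eps \in ( -1, 1 )$, and that equal the Schwarzschild data at $\eps = 0$.
\end{assumption}

No symmetry, analyticity or decay is required.
By Cauchy stability (see, e.g., \cite{rin_book}), we may fix a gauge in which, on any given relatively compact part of the Kruskal spacetime and for small $\eps$, the development is a metric $g_\eps$ that is smooth in $\eps$, with $g_0 = g$.
Set $\mc{I}_\eps := \mc{I} [ g_\eps ]$ and
\begin{equation}
\label{eq.Psi} \Psi := - \tfrac{1}{72} r^6 \, \partial_\eps \operatorname{Im} \mc{I}_\eps |_{ \eps = 0 } \text{.}
\end{equation}
Since $\operatorname{Im} \mc{I}_0 = 0$, this scalar is gauge-invariant.
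It encodes the odd-parity part of the linearized perturbation \cite{dotti, price}.

\subsubsection{The Theorem Statements}

Here are informal versions of the two theorems.

\begin{theorem}[Instability] \label{thm.intro_nl}
Under Assumption \ref{ass.main}, the limit $n := \lim_{ r \searrow 0 } r \Psi$ exists and is smooth on $\mc{S}$.
Let $q \in \mc{S}$ satisfy $n (q) \neq 0$.
Then, near $q$ and at the scale $r \sim \eps$, the rescaled metrics $\eps^{-3} g_\eps$ converge to $g^{ [ n (q) ] }$ as $\eps \searrow 0$, in the sense of connection coefficients and curvature in a parallel frame.
In particular, along suitable timelike geodesics,
\begin{equation}
\label{eq.intro_limit} \eps^6 \mc{I}_\eps \rightarrow 12 [ \rho + i n (q) ]^{-6} \text{,} \qquad \text{locally uniformly in } 0 < \rho < \infty \text{.}
\end{equation}
On a patch of $\mc{S}$ where $n \equiv 0$, either the same holds with $\eps^p$ in place of $\eps$, for some integer $p \geq 2$ and some other function $n \not\equiv 0$, or the geometry remains close to Schwarzschild down to $r \sim \eps^N$, for every $N$.
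\end{theorem}

\begin{theorem}[Scattering] \label{thm.intro_scat}
For the Regge--Wheeler equations of spin $0$, $1$ and $2$, data of finite energy on the two event horizons correspond, through a Hilbert space isomorphism, to the two free coefficients in the expansion at $r = 0$.
If only one horizon carries radiation, then the squared norm of the singular coefficient alone is comparable to the energy flux.
\end{theorem}

The precise statements are Theorems \ref{thm.main} and \ref{thm.scat}, respectively.
Together, they give:

\begin{corollary} \label{thm.intro_cor}
Suppose the linearized data are compactly supported in one exterior region, and that $\Psi$ does not vanish identically on the future event horizon.
Then $n \not\equiv 0$.
Hence, for all small $\eps > 0$, the black hole contains timelike geodesics along which the Kretschmann scalar of $g_\eps$ changes sign at least three times.
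\end{corollary}

\begin{remark}
The Kerr family is the case $n = \pm \cos \theta$.
Theorem \ref{thm.intro_nl} says that its behavior is universal: deep inside the black hole, an odd-parity wave acts as a NUT charge that varies from point to point.
\end{remark}

\begin{remark}
Families as in Corollary \ref{thm.intro_cor} are plentiful, since the constraint equations are linearization stable at asymptotically flat data; see \cite{bartnik}.
This fact is not used in the proofs.
\end{remark}

\subsubsection{Ideas of the Proof}

Both proofs divide the interior into zones by means of a rescaled time.

In the linear problem, the scale is set by the frequency.
We treat the equation as Fuchsian near $r = 0$, as hyperbolic at intermediate radii, and as a short-range perturbation of the free equation near the horizon.
The first two zones, the anisotropic rescaling, and the frequency-dependent logarithm in the asymptotic data follow \cite{li_scat, ss}; the zone method itself is classical for weakly hyperbolic equations \cite{dr}.
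As in \cite{ksr}, low frequencies are controlled through a special static solution.
The lower bound for the singular coefficient then comes from a Wronskian identity.

In the nonlinear problem, the scale is set by $\eps$.
We use a Gaussian frame as in \cite{fsm}, with structure coefficients as unknowns as in \cite{frs}.
Let $t$ be the proper time to the singularity.
The linearized equations have just two growing modes:
\begin{itemize}
\item A mode of size $t^{-1}$, which is a time translation.
We remove it by moving the initial slice.

\item A mode of size $t^{-2/3}$, whose amplitude is a multiple of $n$.
\end{itemize}
Since $2 \cdot \frac{2}{3} > 1$, the self-interaction of the second mode outgrows the first.
Consequently, only finitely many adjustments of the slice are needed for the whole Taylor series in $\eps$ to be ordered by powers of $\eps t^{-2/3}$.
We obtain these sharp rates by upgrading a crude energy estimate with an ODE argument, in the manner of \cite{rin_wave}.
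Grenier's method \cite{gre} then justifies the series until $\eps t^{-2/3}$ reaches a small constant.
At that point, spatial derivatives carry a factor $\eps^{1/2}$, and the solution follows the unique homogeneous orbit with the same expansion, which is \eqref{eq.nut}.

\subsection{Beyond the Main Results}

We follow the solution through any compact part of the first bounce, but not up to $\rho = 0$.
It is not proved here whether a Cauchy horizon, a weak null singularity or further bounces come next.
Likewise, the last alternative in Theorem \ref{thm.intro_nl} falls short of stability all the way to the singularity.

\subsection{Notations}

We use the following conventions:
\begin{itemize}
\item $a \lesssim b$ means $a \leq C b$, and $a \simeq b$ means $a \lesssim b \lesssim a$.
In Section \ref{sec.lin}, constants are independent of the frequencies unless stated otherwise.
In Section \ref{sec.nl}, they are independent of $t$ and $\eps$.

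\item $\jo := ( 1 + \omega^2 )^{1/2}$.

\item Frame indices $I, J, L, M$ and coordinate indices run over $1, 2, 3$, and repeated indices are summed.
The sign of a permutation is $[ I J L ]$.
\end{itemize}

\section{Scattering from the Event Horizon} \label{sec.lin}

The goal of this section is Theorem \ref{thm.scat}, the precise form of Theorem \ref{thm.intro_scat}.

\subsection{Preliminaries}

Let $r_\ast := r + \log ( 1 - r ) \in ( -\infty, 0 )$, so that $\partial_{ r_\ast } = - D \partial_r$, and set
\[
v := r_\ast + y \text{,} \qquad u := r_\ast - y \text{,} \qquad V := e^{ v / 2 } \text{,} \qquad U := e^{ u / 2 } \text{.}
\]
The right event horizon is $\{ U = 0 \}$, parametrized by $v$.
The left one is $\{ V = 0 \}$, parametrized by $u$.

\begin{assumption} \label{ass.rw}
Fix $s \in \{ 0, 1, 2 \}$.
We consider solutions of the \emph{Regge--Wheeler equation}
\begin{equation}
\label{eq.rw} \partial_{ r_\ast }^2 \Psi - \partial_y^2 \Psi + D \big[ - r^{-2} \Delta_{ \Sph^2 } + ( 1 - s^2 ) r^{-3} \big] \Psi = 0
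\end{equation}
that are supported on the spherical harmonics $Y_{ \ell m }$ with $\ell \geq s$.
\end{assumption}

For $s = 0$, this is the wave equation for $r^{-1} \Psi$.
The cases $s = 1, 2$ govern Maxwell fields and linearized gravity.
Write $\lambda := 1 + \ell ( \ell + 1 )$, and let a prime denote $\partial_{ r_\ast }$.
Then, $e^{ - i \omega y } \psi (r) Y_{ \ell m }$ solves \eqref{eq.rw} if and only if
\begin{equation}
\label{eq.ode} \psi'' + ( \omega^2 + \mc{P} ) \psi = 0 \text{,} \qquad \mc{P} := ( 1 - r ) \big[ ( \lambda - 1 ) r^{-3} + ( 1 - s^2 ) r^{-4} \big] \text{.}
\end{equation}

\begin{definition} \label{def.zones}
For $\omega \in \R$, we set
\[
\zeta := \lambda + | \omega |^{1/2} \text{,} \qquad z := \zeta r \text{,} \qquad Q := \omega^2 + \lambda ( 1 - r ) r^{-3} \text{,} \qquad \mc{E} := Q^{1/2} | \psi |^2 + Q^{-1/2} | \psi' |^2 \text{.}
\]
With $r_P := ( 2 \zeta )^{-1} \leq \frac{1}{2}$ and $r_R := 1 - ( 2 \lambda )^{-1} \geq \frac{1}{2}$, the \emph{Fuchsian}, \emph{hyperbolic} and \emph{horizon zones} are
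\[
Z_P := \{ r \leq r_P \} \text{,} \qquad Z_H := \{ r_P \leq r \leq r_R \} \text{,} \qquad Z_R := \{ r \geq r_R \} \text{.}
\]
\end{definition}

\subsection{The Fuchsian Zone}

In terms of $\vartheta := r \partial_r = z \partial_z$, equation \eqref{eq.ode} reads
\begin{equation}
\label{eq.fuchs} [ ( \vartheta - 1 )^2 - s^2 ] \psi = \frac{r}{ 1 - r } ( \vartheta - \lambda + s^2 ) \psi - \frac{ \omega^2 r^4 }{ ( 1 - r )^2 } \psi \text{.}
\end{equation}
The Frobenius method gives a unique solution $\phi_B = r^{ 1 + s } ( 1 + O (r) )$, and a unique solution
\[
\phi_A = \begin{cases} r^{ 1 - s } \big( 1 + \sum_{ j \geq 1, \, j \neq 2s } b_j r^j \big) + \gamma \, \phi_B \log z & s = 1, 2 \text{,} \\ r \sum_{ j \geq 1 } b_j r^j + \phi_B \log z & s = 0 \text{,} \end{cases}
\]
where $b_j$ and $\gamma$ depend on $( \omega, \ell )$.
Both solutions are real.
Their Wronskian $\phi_A \phi_B' - \phi_A' \phi_B$ equals $-2s$ if $s \geq 1$, and $1$ if $s = 0$.
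We define the \emph{asymptotic data} $( A, B )$ of $\psi$ by $\psi = A \phi_A + B \phi_B$.
The singular coefficient is then
\begin{equation}
\label{eq.A} A = \lim_{ r \searrow 0 } r^{ s - 1 } \psi \quad ( s \geq 1 ) \text{,} \qquad A = \lim_{ r \searrow 0 } ( r \log r )^{-1} \psi \quad ( s = 0 ) \text{.}
\end{equation}

\begin{proposition} \label{thm.zp}
Let $\mc{E}_0 := \zeta^{ 2s } | A |^2 + \zeta^{ -2s } | B |^2$.
Then $\mc{E} ( r_P ) \simeq \mc{E}_0$.
Moreover, $| \psi | \lesssim \zeta^{-1} z^{ 1 - s } \mc{E}_0^{1/2}$ on $Z_P$, with an additional factor $| \log z |$ when $s = 0$.
\end{proposition}

\begin{proof}
Substitute $r = z / \zeta$ in \eqref{eq.fuchs}.
The coefficients on the right vanish at $z = 0$, and they are analytic in $| z | < 1$ and in the parameters $( \zeta^{-1}, \lambda \zeta^{-1}, \omega^2 \zeta^{-4} )$, which range over a subset of $[ 0, 1 ]^3$.
The normalized Frobenius solutions in the variable $z$ are $\zeta^{ 1 - s } \phi_A$ and $\zeta^{ 1 + s } \phi_B$.
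They depend continuously on the parameters in this cube, and they form a basis for each value.
Since
\[
\zeta \psi = \zeta^s A \cdot \zeta^{ 1 - s } \phi_A + \zeta^{-s} B \cdot \zeta^{ 1 + s } \phi_B \text{,}
\]
compactness gives the pointwise bound, and also $\zeta^2 ( | \psi |^2 + | \vartheta \psi |^2 ) \simeq \mc{E}_0$ at $z = \frac{1}{2}$.
At that point, we have $Q \simeq \zeta^4$ and $| \psi' | = ( 1 - r ) r^{-2} | \vartheta \psi | \simeq \zeta^2 | \vartheta \psi |$, which completes the proof.
\end{proof}

\subsection{The Hyperbolic Zone}

Here, we use the Liouville--Green transformation; see \cite{olver}.

\begin{proposition} \label{thm.zh}
$\mc{E} ( r_1 ) \simeq \mc{E} ( r_2 )$ for all $r_1, r_2 \in Z_H$.
\end{proposition}

\begin{proof}
Write $\omega^2 + \mc{P} = Q + \mc{R}$.
Since $( Q - \omega^2 )' = ( 3 - 2r ) r^{-2} ( Q - \omega^2 )$, we have
\[
| Q' | \lesssim r^{-2} Q \text{,} \qquad | Q'' | \lesssim r^{-4} Q \text{,} \qquad | \mc{R} | \lesssim r^{-4} \text{.}
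\]
The functions $X_1 := Q^{1/4} \psi$ and $X_2 := Q^{-1/4} [ \psi' + \frac{ Q' }{ 4 Q } \psi ]$ satisfy
\[
X_1' = Q^{1/2} X_2 \text{,} \qquad X_2' = - Q^{1/2} X_1 + E X_1 \text{,} \qquad E := Q^{-1/2} \Big[ \frac{ Q'' }{ 4 Q } - \frac{ 5 ( Q' )^2 }{ 16 Q^2 } - \mc{R} \Big] \text{.}
\]
Now, $r^4 Q = \omega^2 r^4 + \lambda r ( 1 - r )$.
On $Z_H$, this is $\gtrsim z$ where $r \leq \frac{1}{2}$, because $z \geq \frac{1}{2}$ and one of $\lambda$, $| \omega |^{1/2}$ is at least $\frac{1}{2} \zeta$.
Where $r \geq \frac{1}{2}$, it is $\gtrsim \lambda ( 1 - r ) \geq \frac{1}{2}$.
Hence $| Q' | Q^{-3/2} \lesssim ( r^4 Q )^{-1/2} \lesssim 1$, which gives $| X_1 |^2 + | X_2 |^2 \simeq \mc{E}$.
Moreover,
\[
\int_{ Z_H } | E | \, | d r_\ast | \lesssim \int_{ r_P }^{ r_R } ( r^4 Q )^{-1/2} \frac{ dr }{ r ( 1 - r ) } \lesssim \int_{1/2}^\infty \xi^{-3/2} \, d \xi \lesssim 1 \text{,}
\]
where we substituted $\xi = z$ for $r \leq \frac{1}{2}$, and $\xi = \lambda ( 1 - r )$ for $r \geq \frac{1}{2}$.
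The terms containing $Q^{1/2}$ are skew-symmetric, so Gronwall's inequality concludes the proof.
\end{proof}

\subsection{The Horizon Zone}

On $Z_R$, set $\xi := r_\ast - r_\ast ( r_R ) \leq 0$.
Then $| \mc{P} | \lesssim \lambda ( 1 - r ) \simeq e^\xi$.
We define solutions $\psi_1$, $\psi_2$ of \eqref{eq.ode} through the Volterra equations
\begin{equation}
\label{eq.volterra} \psi_j ( \xi ) = \psi_j^0 ( \xi ) - \int_{ -\infty }^\xi \frac{ \sin \omega ( \xi - \xi' ) }{ \omega } ( \mc{P} \psi_j ) ( \xi' ) \, d \xi' \text{,} \qquad \psi_1^0 := \cos \omega \xi \text{,} \quad \psi_2^0 := \frac{ \sin \omega \xi }{ \omega } \text{.}
\end{equation}

\begin{proposition} \label{thm.zr}
If $\psi = \alpha_1 \psi_1 + \alpha_2 \psi_2$, then $\mc{E} ( r_R ) \simeq \jo | \alpha_1 |^2 + \jo^{-1} | \alpha_2 |^2$.
\end{proposition}

\begin{proof}
The kernel in \eqref{eq.volterra} is $O ( \jo^{-1} ( 1 + | \xi' | ) )$, and $( 1 + | \xi' | )^2 e^{ \xi' }$ is integrable on $( -\infty, 0 )$.
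Iteration yields $| \psi_1 | \lesssim 1$ and $| \psi_2 | \lesssim \jo^{-1} ( 1 + | \xi | )$, and then $| \psi_1' | + | \psi_2' | \lesssim 1$ at $\xi = 0$.
Thus, the matrix taking $( \jo^{1/2} \alpha_1, \jo^{-1/2} \alpha_2 )$ to $( \jo^{1/2} \psi, \jo^{-1/2} \psi' ) |_{ \xi = 0 }$ is bounded.
Its determinant is the Wronskian of $\psi_1$ and $\psi_2$, which is $1$, so its inverse is bounded as well.
Finally, $Q ( r_R ) \simeq \jo^2$.
\end{proof}

The next lemma is where the restriction $\ell \geq s$ enters.

\begin{lemma} \label{thm.static}
For $\omega = 0$, the solution $\phi_B$ is a polynomial in $r$, with $\phi_B (1) \neq 0$.
Furthermore, the singular coefficient $A_1 ( \omega )$ of $\psi_1$ satisfies $\zeta^s | A_1 ( \omega ) | \lesssim | \omega |$ for $| \omega | \leq 1$.
\end{lemma}

\begin{proof}
For $\omega = 0$, equation \eqref{eq.fuchs} is equivalent to $[ ( \vartheta - 1 )^2 - s^2 ] \psi = r [ \vartheta ( \vartheta - 1 ) - \ell ( \ell + 1 ) ] \psi$.
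The series for $\phi_B$ starts at $r^{ s + 1 }$ and hence terminates at $r^{ \ell + 1 }$.
As $\psi_2$ is unbounded at the horizon, $\phi_B$ is a nonzero multiple of $\psi_1$.
Therefore, $\phi_B (1) \neq 0$ and $A_1 (0) = 0$.

Next, let $\omega$ be complex, with $| \omega | < \frac{1}{4}$.
The kernel in \eqref{eq.volterra} is then at most $| \xi - \xi' | e^{ | \xi - \xi' | / 4 }$, so the iteration still converges, and $( \psi_1, \psi_1' ) |_{ \xi = 0 }$ is holomorphic in $\omega$ and uniformly bounded.
The proofs of Propositions \ref{thm.zp} and \ref{thm.zh} also apply, with $\zeta$ and $Q$ frozen at their values for $\omega = 0$.
In the former, $\omega^2 \lambda^{-4}$ now ranges over a compact disc; in the latter, $\omega^2$ is absorbed into $\mc{R}$.
Since $A_1$ is a fixed multiple of the Wronskian of $\psi_1$ and $\phi_B$, it follows that $\lambda^s A_1$ is holomorphic and bounded on this disc, uniformly in $\ell$.
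The Schwarz lemma gives the claim for $| \omega | < \frac{1}{4}$.
For real $\frac{1}{4} \leq | \omega | \leq 1$, it follows directly from Propositions \ref{thm.zp}--\ref{thm.zr}.
\end{proof}

\subsection{Scattering and Asymptotics}

Let $\psi_R$ be the solution of \eqref{eq.ode} with $\psi_R - e^{ - i \omega r_\ast } \rightarrow 0$ at the horizon, constructed as in \eqref{eq.volterra}.
Let $\mf{m} ( \omega, \ell )$ be its singular coefficient, and set $\psi_L := \overline{ \psi_R }$.

\begin{proposition} \label{thm.modes}
Let $\omega \in \R \setminus \{ 0 \}$ and $\psi = a_R \psi_R + a_L \psi_L$.
Then $A = \mf{m} a_R + \bar{ \mf{m} } a_L$, and
\begin{align}
\label{eq.modes} \omega^2 ( | a_R |^2 + | a_L |^2 ) &\simeq \jo \zeta^{ 2s } | A |^2 + \omega^2 \jo^{-1} \zeta^{ -2s } | B |^2 \text{,} \\
\label{eq.mult} | \mf{m} | &\simeq | \omega | \jo^{ -1/2 } \zeta^{-s} \text{.}
\end{align}
\end{proposition}

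\begin{proof}
The formula for $A$ holds because \eqref{eq.ode} is real.
Comparing behaviors at the horizon, we find $\omega^2 | \alpha_1 |^2 + | \alpha_2 |^2 = 2 \omega^2 ( | a_R |^2 + | a_L |^2 )$.
Propositions \ref{thm.zp}--\ref{thm.zr} give
\begin{equation}
\label{eql.modes} \jo | \alpha_1 |^2 + \jo^{-1} | \alpha_2 |^2 \simeq \zeta^{ 2s } | A |^2 + \zeta^{ -2s } | B |^2 \text{,}
\end{equation}
and this proves \eqref{eq.modes} for $| \omega | \geq 1$.

For $| \omega | \leq 1$, let $\mc{M}$ be the matrix taking $( \alpha_1, \alpha_2 )$ to $( \zeta^s A, \zeta^{-s} B )$.
By \eqref{eql.modes}, both $\mc{M}$ and $\mc{M}^{-1}$ are bounded.
By Lemma \ref{thm.static}, $| \mc{M}_{11} | \lesssim | \omega |$, and so $| ( \mc{M}^{-1} )_{22} | \lesssim | \omega |$ by Cramer's rule.
Hence
\[
\zeta^s | A | + | \omega | \zeta^{-s} | B | \simeq | \omega \alpha_1 | + | \alpha_2 | \text{,}
\]
which is \eqref{eq.modes}.

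Now take $( a_R, a_L ) = ( 1, 0 )$.
The upper bound in \eqref{eq.mult} is contained in \eqref{eq.modes}.
For the lower bound, note that $\operatorname{Im} ( \bar{\psi} \psi' )$ is constant.
It equals $-\omega$ at the horizon, and it is a fixed nonzero multiple of $\operatorname{Im} ( \bar{A} B )$.
Thus $| \omega | \lesssim | \mf{m} | | B |$, while $| B | \lesssim \jo^{1/2} \zeta^s$ by \eqref{eq.modes}.
\end{proof}

We now return to physical space.
Let $\hat{f} ( \omega, \ell, m )$ denote the coefficient of $e^{ - i \omega y } Y_{ \ell m }$ in a function $f$ on $\R \times \Sph^2$, with the unitary normalization.
Let $\mc{X}^{ a, b }$ be the Hilbert space of such $f$, supported on $\ell \geq s$, with norm $\| \jo^a \zeta^b \hat{f} \|_{ L^2 }$.
Given horizon data $f_R (v)$ and $f_L (u)$, we set
\[
a_R := \hat{f}_R ( \omega, \cdot ) \text{,} \quad a_L := \hat{f}_L ( -\omega, \cdot ) \text{,} \qquad \mc{F}_R := \| \partial_v f_R \|_{ L^2 }^2 \text{,} \quad \mc{F}_L := \| \partial_u f_L \|_{ L^2 }^2 \text{.}
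\]
When the fluxes $\mc{F}_R$, $\mc{F}_L$ are finite, $\omega a_R$ and $\omega a_L$ are defined in $L^2$ through $\partial_v f_R$ and $\partial_u f_L$.
From now on, $A$ and $B$ also denote the functions on $\mc{S}$ whose Fourier coefficients are the asymptotic data of $a_R \psi_R + a_L \psi_L$.

\begin{theorem} \label{thm.scat}
Suppose Assumption \ref{ass.rw} holds.
\begin{itemize}
\item \emph{Scattering:} The map $( \partial_v f_R, \partial_u f_L ) \mapsto ( A, \partial_y B )$ is an isomorphism
\[
\mc{X}^{ 0, 0 } \oplus \mc{X}^{ 0, 0 } \rightarrow \mc{X}^{ \frac{1}{2}, s } \oplus \mc{X}^{ -\frac{1}{2}, -s } \text{.}
\]
Moreover, $\hat{A} = \mf{m} a_R + \bar{ \mf{m} } a_L$, and
\begin{equation}
\label{eq.flux} \big| \mc{F}_R^{1/2} - \mc{F}_L^{1/2} \big| \lesssim \| A \|_{ \mc{X}^{ 1/2, s } } \lesssim \mc{F}_R^{1/2} + \mc{F}_L^{1/2} \text{.}
\end{equation}

\item \emph{Asymptotics:} Let $\Psi$ solve \eqref{eq.rw} and be smooth in $\{ U, V \geq 0, \, UV < 1 \}$, and suppose its traces $f_R$, $f_L$ have finite fluxes.
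Then, for each spherical harmonic component of $\Psi$, the limit \eqref{eq.A} exists for all $y$, and it equals the corresponding component of $A$.
\end{itemize}
\end{theorem}

\begin{proof}
For each $\omega \neq 0$, the map $( a_R, a_L ) \mapsto ( \hat{A}, \hat{B} )$ is a linear bijection.
Hence, the first part follows from Proposition \ref{thm.modes}, Plancherel's theorem and the triangle inequality.

For the second part, fix $( \ell, m )$, on which constants may now depend.
Subtracting a multiple of the static solution from Lemma \ref{thm.static} changes neither the fluxes nor the limit \eqref{eq.A}.
We may therefore assume that $\Psi$ vanishes at $U = V = 0$.

Suppose first that $f_R$ and $f_L$ vanish for large $v$ and $u$.
Being smooth in $V$ and $U$, they are then Schwartz functions of $v$ and $u$.
Consider
\[
\tilde{\Psi} := ( 2 \pi )^{-1/2} \int_\R e^{ - i \omega y } ( a_R \psi_R + a_L \psi_L ) \, d \omega \text{.}
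\]
The Volterra equation gives $\psi_R = e^{ - i \omega r_\ast } + O ( 1 - r )$ near the horizon, uniformly in $\omega$.
Thus, $\tilde{\Psi} = f_R (v) + f_L (u) + O ( UV )$, so $\tilde{\Psi}$ is continuous up to the horizons and has the same traces as $\Psi$.
Both functions solve $\partial_U \partial_V \Psi = - ( UV )^{-1} \mc{P} \Psi$, whose coefficient is smooth.
Integrating over characteristic rectangles and applying Gronwall's inequality, we obtain $\tilde{\Psi} = \Psi$.
By Propositions \ref{thm.zp}--\ref{thm.zr}, the quotients in \eqref{eq.A} for $\psi = \psi_R$ are bounded by a power of $\jo$, uniformly in $r \leq \frac{1}{2}$.
The claim now follows by dominated convergence.

In general, multiply the data by $\chi ( v / N )$ and $\chi ( u / N )$, where $\chi = 1$ on $( -\infty, 1 ]$ and $\chi = 0$ on $[ 2, \infty )$.
This does not change the solution in $\{ | y | < N \}$.
Since $f_R (v) = o ( v^{1/2} )$ and $f_L (u) = o ( u^{1/2} )$ at $+\infty$, the derivatives of the truncated data converge in $L^2$ as $N \nearrow \infty$.
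The claim then follows from the first part.
\end{proof}

\section{The Einstein Equations Near the Singularity} \label{sec.nl}

Throughout this section, Assumption \ref{ass.main} is in force.
We state and prove the nonlinear result, Theorem \ref{thm.main}.
The argument is independent of Section \ref{sec.lin}.

\subsection{Preliminaries}

The proper time to the singularity in \eqref{eq.schw} is
\[
t := \int_0^r D^{-1/2} = \tfrac{2}{3} r^{3/2} ( 1 + O (r) ) \text{.}
\]
Fix a value $t_0$ of this function.
A \emph{patch} is an open set $\mc{U} \subseteq \mc{S}$ that, after a rotation, is relatively compact in the domain of the coordinates $x = ( y, \theta, \varphi )$.
We fix a patch $\mc{U}$.

\subsubsection{Gaussian Charts}

\begin{definition} \label{def.chart}
Given finitely many $\beta_j \in C^\infty ( \mc{U} )$, $j \geq 1$, consider the hypersurface
\[
\Big\{ t = t_0 + \sum_j \eps^j \beta_j (x) \Big\} \text{.}
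\]
Transport $x$ along its future normal $g_\eps$-geodesics, and redefine $t$ as $t_0$ minus the proper time along them.
We call $( t, x )$ a \emph{Gaussian chart}.
Its frame consists of $e_0 := \partial_t$ and the vector fields $e_I = e_I^i \partial_i$ obtained by applying the Gram--Schmidt process to $\partial_1, \partial_2, \partial_3$ at $t = t_0$ and then parallel transporting along $e_0$.
Finally, we set
\[
k_{IJ} := g_\eps ( \nabla_{ e_I } e_0, e_J ) \text{,} \qquad [ e_I, e_J ] =: c_{IJL} e_L \text{.}
\]
\end{definition}

On each compact subset of $( 0, t_0 ] \times \mc{U}$, the chart exists for small $\eps$, and $( e, k, c )$ is smooth in $\eps$.
From $[ e_0, e_I ] = - k_{IJ} e_J$, the Jacobi identity and the vacuum equations, we have
\begin{align}
\label{eq.evol} \partial_t e_I^i &= - k_{IJ} e_J^i \text{,} \\
\notag \partial_t k_{IJ} &= - ( \tr k ) k_{IJ} - \overline{ \operatorname{Ric} }_{IJ} \text{,} \\
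\notag \partial_t c_{IJL} &= - k_{IM} c_{MJL} - k_{JM} c_{IML} + c_{IJM} k_{ML} - e_I k_{JL} + e_J k_{IL} \text{.}
\end{align}
The spatial Ricci tensor $\overline{ \operatorname{Ric} }$ is a sum of terms linear in the $e_I c$ and terms quadratic in $c$.
More generally, by the Gauss--Codazzi and vacuum equations, every frame component of the spacetime curvature has the schematic form
\begin{equation}
\label{eq.curv} R = e_I ( k, c ) + ( k, c ) \ast ( k, c ) \text{,}
\end{equation}
where $\ast$ denotes a bilinear expression with constant coefficients.

For energy estimates, we use a symmetric hyperbolic form of the equations, a variant of the one in \cite{fsm}.
Let $\Gamma_{IJ} := \frac{1}{2} [ JLM ] \, g_\eps ( \nabla_{ e_I } e_L, e_M )$.
By the Koszul formula, $\Gamma$ and $c$ are related by a constant linear bijection.

\begin{lemma} \label{thm.sym}
Up to terms of the form $( k, \Gamma ) \ast ( k, \Gamma )$, we have
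\begin{equation}
\label{eq.maxwell} \partial_t k_{IJ} = - [ ILM ] \, e_L \Gamma_{MJ} \text{,} \qquad \partial_t \Gamma_{IJ} = [ ILM ] \, e_L k_{MJ} \text{.}
\end{equation}
\end{lemma}

\begin{proof}
Write $R_{ \alpha \beta \mu \nu } := g_\eps ( R ( e_\alpha, e_\beta ) e_\mu, e_\nu )$, and let $\equiv$ denote equality up to quadratic terms.
Since the frame is parallel along $e_0$, we have $\partial_t k_{IJ} \equiv R_{0I0J}$ and $\partial_t \Gamma_{IJ} \equiv \frac{1}{2} [ JLM ] R_{0ILM}$.
In vacuum, the last expression is symmetric in $I, J$, and
\[
R_{0I0J} = - \tfrac{1}{4} [ ILM ] [ J L' M' ] R_{ L M L' M' } \text{.}
\]
It remains to insert the Codazzi and Gauss equations,
\[
R_{0JLM} \equiv e_L k_{MJ} - e_M k_{LJ} \text{,} \qquad \tfrac{1}{2} [ J L' M' ] R_{ L M L' M' } \equiv e_L \Gamma_{MJ} - e_M \Gamma_{LJ} \text{.} \qedhere
\]
\end{proof}

For each $J$, the system \eqref{eq.maxwell} has the principal part of Maxwell's equations.

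\begin{lemma} \label{thm.cont}
Let $\Omega_t \subseteq \mc{U}$ be closed balls that shrink smoothly as $t$ decreases and that have positive radius at $t_\ast \in \R$.
Suppose the chart is defined on $\{ t_\ast < t \leq t_1, \, x \in \Omega_t \}$, that the lateral boundary of this region is uniformly spacelike, and that $( e, k, c )$ is bounded in $C^1 ( \Omega_t )$.
Then, the vacuum metric and the chart extend to such a region with a smaller $t_\ast$.
\end{lemma}

\begin{proof}
The energy estimates for \eqref{eq.maxwell} and the first equation of \eqref{eq.evol} bound all higher derivatives, since the lateral boundary terms have a favorable sign.
Also, $\partial_t \det e = - \tr k \det e$, so the frame does not degenerate.
Hence, the induced data extend smoothly to $\Omega_{ t_\ast }$ and satisfy the constraints there.
By local existence, they have a development on a neighborhood of $\Omega_{ t_\ast }$ within its domain of dependence.
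As the lateral boundary is strictly spacelike, the normal geodesics extend the chart for a short time.
\end{proof}

The regions obtained in this way are developments of a spacelike ball.
As usual, we regard them as parts of the maximal Cauchy development.

\subsubsection{Normalized Unknowns}

Set
\[
w := ( F, K, C ) := ( t^{2/3} e, \, t k, \, t c ) \text{.}
\]
Then, \eqref{eq.evol} and its symmetric hyperbolic form become, respectively,
\begin{align}
\label{eq.sys1} t \partial_t w &= \mc{N} (w) + t^{1/3} F \ast \partial_x w \text{,} \\
\label{eq.sys2} t \partial_t w &= \mc{N}' (w) + t^{1/3} F_I^i \mc{A}^I \partial_i w \text{.}
\end{align}
Here, $\mc{N}$ and $\mc{N}'$ are quadratic polynomials, and the $\mc{A}^I$ are constant matrices that are symmetric for the Euclidean norm of $( F, K, t \Gamma )$.
Our solutions satisfy \emph{both} systems.
We use \eqref{eq.sys1} for sharp asymptotics and \eqref{eq.sys2} for energy estimates.

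\begin{definition} \label{def.O}
For $a \in \R$, let $\mc{O}^a$ be the set of smooth $f$ on $( 0, t_0 ] \times \mc{U}$ such that $| \partial_x^\alpha f | \lesssim t^a$ for every $\alpha$, locally uniformly in $x$.
We also define the Taylor coefficients
\[
w_j = ( F_j, K_j, C_j ) := \tfrac{1}{ j! } \partial_\eps^j w |_{ \eps = 0 } \text{,} \qquad j \geq 0 \text{,}
\]
which are smooth on all of $( 0, t_0 ] \times \mc{U}$.
\end{definition}

For $\eps = 0$, the frame is $D^{-1/2} \partial_y$, $r^{-1} \partial_\theta$, $( r \sin \theta )^{-1} \partial_\varphi$.
A direct computation gives
\begin{align}
\label{eq.w0} w_0 - w_\ast \in \mc{O}^{1/3} \text{,} \qquad w_\ast &:= ( F_\ast, P, 0 ) \text{,} \\
\notag P := \operatorname{diag} ( - \tfrac{1}{3}, \tfrac{2}{3}, \tfrac{2}{3} ) \text{,} \qquad F_\ast &:= ( \tfrac{2}{3} )^{2/3} \operatorname{diag} ( 0, 1, 1 / \sin \theta ) \text{.}
\end{align}
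Moreover, $\mc{N} ( w_\ast ) = 0$.
By \eqref{eq.evol}, the linearization $\mc{L} := d \mc{N} ( w_\ast )$ acts by
\begin{align*}
\mc{L} ( \dot{F}, \dot{K}, \dot{C} ) &= \big( ( \tfrac{2}{3} - P ) \dot{F} - \dot{K} F_\ast, \; - ( \tr \dot{K} ) P, \; \dot{C}^\sharp \big) \text{,} \\
\dot{C}^\sharp_{IJL} &:= ( 1 + P_{LL} - P_{II} - P_{JJ} ) \dot{C}_{IJL} \qquad \text{(no sum).}
\end{align*}
This operator is block triangular, and its spectrum does not depend on $x$.
It consists of:
\begin{itemize}
\item The simple eigenvalue $-1$, with eigenvector $\mathbf{u} := ( \frac{2}{3} F_\ast, P, 0 )$.

\item The simple eigenvalue $-\frac{2}{3}$, whose eigenvector $\mathbf{v}$ has $C_{231} = - C_{321} = 1$ as its only nonzero entries.

\item The nonnegative eigenvalues $0$, $\frac{1}{3}$, $1$, $\frac{4}{3}$.
\end{itemize}

\subsubsection{The Model Solution}

For \eqref{eq.nut}, we use the proper time
\begin{equation}
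\label{eq.T} T := \tfrac{2}{3} \rho^{3/2} - \int_\rho^\infty \big( \sqrt{ \xi + n^2 \xi^{-1} } - \sqrt{ \xi } \big) \, d \xi \text{,} \qquad \frac{ dT }{ d \rho } = \mf{a}^{-1} \text{.}
\end{equation}
It ranges over $( - \tau | n |^{3/2}, \infty )$, where $\tau := \int_0^\infty ( \sqrt{ \xi + \xi^{-1} } - \sqrt{ \xi } ) \, d \xi \in ( 0, \infty )$.
The orthonormal frame displayed in \eqref{eq.nut} is parallel along $\partial_T$, and its coefficients depend only on $T$:
\begin{equation}
\label{eq.nut_kc} k^{ [n] } = \operatorname{diag} \big( \partial_\rho \mf{a}, \, \mf{a} \rho \mf{b}^{-2}, \, \mf{a} \rho \mf{b}^{-2} \big) \text{,} \qquad c^{ [n] }_{231} = - c^{ [n] }_{321} = - 2 n \mf{a} \mf{b}^{-2} \text{.}
\end{equation}
All other entries of $c^{ [n] }$ vanish.
We complete these with $e^{ [n] } := \mf{b}^{-1} \operatorname{diag} ( 0, 1, 1 / \sin \theta )$.
Since $g^{ [n] }$ is Ricci-flat, $( e, k, c )^{ [n] }$ solves both \eqref{eq.evol} and its symmetric form with the spatial derivatives deleted.

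As $T \nearrow \infty$, we have $T = \frac{2}{3} \rho^{3/2} ( 1 + O ( \rho^{-2} ) )$.
Hence, $W^{ [n] } := ( T^{2/3} e^{ [n] }, T k^{ [n] }, T c^{ [n] } )$ satisfies
\begin{equation}
\label{eq.nut_exp} T \partial_T W^{ [n] } = \mc{N} ( W^{ [n] } ) \text{,} \qquad W^{ [n] } = w_\ast + \kappa n \, T^{-2/3} \mathbf{v} + O ( T^{-4/3} ) \text{,} \qquad \kappa := - \tfrac{4}{3} ( \tfrac{2}{3} )^{2/3} \text{.}
\end{equation}

\subsection{The Taylor Expansion}

We now determine the growth of each $w_j$.

\subsubsection{Crude Bounds}

Given $q \in \mc{U}$, let $B_\varrho$ be the coordinate ball of radius $\varrho$ about $q$, where $\bar{B}_{ 2 \varrho } \subseteq \mc{U}$.
Set
\[
\Omega_t := \bar{B}_{ \varrho + \Lambda t^{1/3} } \text{,} \qquad \| \cdot \|_m := \| \cdot \|_{ H^m ( \Omega_t ) } \text{,} \qquad t \leq t_1 \text{,}
\]
where $\Lambda$ is large and $t_1 \leq t_0$ satisfies $\Lambda t_1^{1/3} \leq \varrho$.
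Light travels at coordinate speed $O ( t^{-2/3} | F | )$.
We can thus choose $\Lambda$ so that the lateral boundary is uniformly spacelike as long as $\| w - w_0 \|_3 \leq 2$.

\begin{lemma} \label{thm.crude}
For each $j \geq 1$, there is $b > 0$ such that $w_j \in \mc{O}^{-b}$.
\end{lemma}

\begin{proof}
We use induction on $j$.
By \eqref{eq.sys2} and \eqref{eq.w0},
\[
t \partial_t w_j = d \mc{N}' ( w_\ast ) w_j + t^{1/3} ( F_0 )_I^i \mc{A}^I \partial_i w_j + \mc{O}^{1/3} \cdot w_j + S \text{,}
\]
where $S$ is quadratic in $w_1, \dots, w_{ j - 1 }$ and their first derivatives.
Thus, $S \in \mc{O}^{-b}$ for some $b$, and we may take $b > b_0 := \sup_{ \mc{U} } | d \mc{N}' ( w_\ast ) |$.
The energy estimate gives, for all $m \geq 0$,
\[
- t \partial_t \| w_j \|_m \leq ( b_0 + C_m t^{1/3} ) \| w_j \|_m + C_m \| w_j \|_{ m - 1 } + C_m t^{-b} \text{,}
\]
where the middle term is absent for $m = 0$.
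By Gronwall's inequality and induction on $m$, we have $\| w_j \|_m \lesssim t^{-b}$ for every $m$.
As $q$ is arbitrary, the lemma follows by Sobolev embedding.
\end{proof}

\subsubsection{Sharp Bounds}

From \eqref{eq.sys1} and \eqref{eq.w0}, we obtain
\begin{align}
\label{eq.wj} t \partial_t w_j - \mc{L} w_j &= \mc{O}^{1/3} \cdot ( w_j, \partial_x w_j ) + S_j \text{,} \\
\notag S_j &= \sum_{ 0 < l < j } \big( w_l \ast w_{ j - l } + t^{1/3} w_l \ast \partial_x w_{ j - l } \big) \text{.}
\end{align}

\begin{lemma} \label{thm.sharp}
Suppose $S_j \in \mc{O}^{-a}$, where $a > 0$ and $a \notin \{ \frac{2}{3}, 1 \}$.
\begin{enumerate}
\item If $a > 1$, then $w_j \in \mc{O}^{-a}$.

\item If $a < 1$, then $\beta := \lim_{ t \searrow 0 } t \tr K_j$ exists and is smooth.
If $\beta \equiv 0$ and $a > \frac{2}{3}$, then $w_j \in \mc{O}^{-a}$.

\item If $a < \frac{2}{3}$ and $\beta \equiv 0$, then there are $n_j \in C^\infty ( \mc{U} )$ and $a' < \frac{2}{3}$ with $w_j - \kappa n_j t^{-2/3} \mathbf{v} \in \mc{O}^{ -a' }$.
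If also $n_j \equiv 0$, then $w_j \in \mc{O}^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $w_j \in \mc{O}^{-b}$, and let $b' \geq \max ( a, b - \frac{1}{3} )$, with $b' \notin \{ \frac{2}{3}, 1 \}$.
The right-hand side of \eqref{eq.wj} is then in $\mc{O}^{ -b' }$.
Project the equation onto the generalized eigenspaces of $\mc{L}$, which are smooth in $x$.
For eigenvalues greater than $-b'$, apply variation of constants from $t = t_0$; the logarithms arising from Jordan blocks and their $x$-derivatives are absorbed by the strict inequality.
For eigenvalues less than $-b'$, integrate from $t = 0$ instead.
The result is
\begin{equation}
\label{eql.sharp} w_j - \beta t^{-1} \mathbf{u} - \kappa n_j t^{-2/3} \mathbf{v} \in \mc{O}^{ -b' } \text{,}
\end{equation}
with smooth $\beta$ and $n_j$.
Here, the $\beta$-term is present only if $b' < 1$, and the $n_j$-term only if $b' < \frac{2}{3}$.

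We start from Lemma \ref{thm.crude} and iterate.
Each step lowers $b$ by at least $\frac{1}{4}$, until either $b = a$ or one of the two explicit terms appears.
The coefficients in \eqref{eql.sharp} are uniquely determined by $w_j$, so the iteration continues if the term that appears is zero.
Since $\tr P = 1$, the coefficient of $\mathbf{u}$ is the limit in (2).
This proves all three statements.
\end{proof}

\begin{lemma} \label{thm.gauge}
Adding $\beta \in C^\infty ( \mc{U} )$ to the function $\beta_j$ in Definition \ref{def.chart} leaves $w_0, \dots, w_{ j - 1 }$ unchanged, and it changes $t \tr K_j$ by $- \beta + \mc{O}^{2/3}$.
\end{lemma}

\begin{proof}
The unknown $w$ is smooth jointly in $\eps$ and in the amplitude $\eps'$ of an additional displacement $\eps' \beta$, and we are setting $\eps' = \eps^j$.
Hence, $w_l$ is unchanged for $l < j$, and $w_j$ changes by the first variation in $\eps'$, computed in the exact Schwarzschild metric.

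There, the eikonal equation shows that the new time function is $t' = t - \eps' \beta (x) + O ( \eps'^2 )$.
Let $H (t)$ and $\Delta_t$ be the mean curvature and the Laplacian of the original slices.
Then
\[
\tr k = - \Box_g t' = H (t) + \eps' \Delta_t \beta + O ( \eps'^2 ) = H ( t' ) + \eps' ( \beta \, \partial_t H + \Delta_t \beta ) + O ( \eps'^2 ) \text{.}
\]
Finally, $t^2 \partial_t H + 1$ and $t^2 \Delta_t \beta$ both lie in $\mc{O}^{2/3}$.
\end{proof}

\begin{proposition} \label{thm.taylor}
One of the following holds:
\begin{enumerate}
\item[(a)] There are $p \in \N$, a Gaussian chart and $n_p \not\equiv 0$ such that, for some $a' < \frac{2}{3}$ and all $\eta > 0$,
\begin{align}
\label{eq.taylor} w_j &\in \mc{O}^{ -\eta } \quad ( 0 < j < p ) \text{,} & w_p - \kappa n_p t^{-2/3} \mathbf{v} &\in \mc{O}^{ -a' } \text{,} \\
\notag w_j &\in \mc{O}^{ - \frac{2}{3} - \eta } \quad ( p < j < 2p ) \text{,} & w_j &\in \mc{O}^{ - \frac{ 2j }{ 3p } } \quad ( j \geq 0 ) \text{.}
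\end{align}

\item[(b)] For each $N \in \N$, there is a Gaussian chart with $w_j \in \mc{O}^{ -\eta }$ for all $j \leq N$ and $\eta > 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $\beta_1, \beta_2, \dots$ in turn.
Suppose $w_l \in \mc{O}^{ -\eta }$ for all $l < j$ and all $\eta > 0$; for $j = 1$, this holds by \eqref{eq.w0}.
Then, the same is true of $S_j$.
By Lemmas \ref{thm.sharp} and \ref{thm.gauge}, we can choose $\beta_j$ so that $t \tr K_j \rightarrow 0$, and then Lemma \ref{thm.sharp}(3) defines $n_j$.
If $n_j \equiv 0$, then $w_j \in \mc{O}^{ -\eta }$ for all $\eta > 0$, and we go on.
If this happens for every $j$, then (b) holds.

Otherwise, let $p$ be the first index with $n_p \not\equiv 0$.
For $p < j < 2p$, each product in $S_j$ has at most one factor of index at least $p$.
Inductively, $S_j \in \mc{O}^{ -2/3 - \eta }$.
We choose $\beta_j$ as before and apply Lemma \ref{thm.sharp}(2).
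The last bound in \eqref{eq.taylor} now holds for all $j < 2p$.

For $j \geq 2p$, we set $\beta_j := 0$.
Inductively, $S_j \in \mc{O}^{ - 2j / ( 3p ) }$.
Since $\frac{ 2j }{ 3p } \geq \frac{4}{3} > 1$, Lemma \ref{thm.sharp}(1) applies.
\end{proof}

\begin{lemma} \label{thm.n1}
The function $n_1$ from the preceding proof equals $\lim_{ r \searrow 0 } r \Psi$, and the convergence is locally uniform.
\end{lemma}

\begin{proof}
By \eqref{eq.curv}, $t^4 \mc{I}_\eps$ is the sum of a polynomial $\mc{J} (w)$ and of polynomials in $( w, \partial_x w )$ multiplied by $t^{1/3}$ or $t^{2/3}$.
Hence, by \eqref{eq.w0} and Lemma \ref{thm.sharp}(3),
\[
t^4 \partial_\eps \mc{I}_\eps |_{ \eps = 0 } = \kappa n_1 t^{-2/3} \, d \mc{J} ( w_\ast ) \mathbf{v} + o ( t^{-2/3} ) \text{.}
\]
To evaluate the constant, note that $\mc{J} ( W^{ [n] } ) = 12 T^4 ( \rho + i n )^{-6}$, by \eqref{eq.nut_I}.
Expanding both sides using \eqref{eq.nut_exp} gives $\kappa \, d \mc{J} ( w_\ast ) \mathbf{v} = - 72 i ( \frac{2}{3} )^{ 14/3 }$.
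As $t \sim \frac{2}{3} r^{3/2}$, we conclude that $\partial_\eps \mc{I}_\eps |_{ \eps = 0 } = - 72 i n_1 r^{-7} + o ( r^{-7} )$.
The lemma follows from \eqref{eq.Psi}, which is gauge-invariant.
\end{proof}

\subsection{The Kasner Zone}

The next step is to show that the Taylor series describes the true solution for as long as its terms decrease.

\begin{proposition} \label{thm.kasner}
For each $m \geq 3$, there is $b_m > 0$, depending only on $m$, $\varrho$, $\mc{U}$ and $t_0$, with the following property.
Suppose $\eta > 0$ and $N \in \N$ satisfy $( N + 1 ) \eta > b_m$, and that $w_j \in \mc{O}^{ - j \eta }$ for $1 \leq j \leq N$.
Then, there is $\delta > 0$ such that for all small $\eps > 0$, the chart extends to
\[
\{ t \leq t_1, \ \sigma \leq \delta, \ x \in \Omega_t \} \text{,} \qquad \sigma := \eps t^{ -\eta } \text{,}
\]
and on this region,
\begin{equation}
\label{eq.kasner} \Big\| w - \sum_{ j = 0 }^N \eps^j w_j \Big\|_m \lesssim \sigma^{ N + 1 } \text{.}
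\end{equation}
\end{proposition}

\begin{proof}
Let $w^N := \sum_{ j \leq N } \eps^j w_j$ and $X := w - w^N$.
For $\delta$ small, depending on $N$, we have $\| w^N - w_0 \|_{ m + 1 } \leq 1$.
Since \eqref{eq.sys2} is quadratic, $w^N$ solves it up to an error $\mc{R}^N$ consisting of products of $\eps^j w_j$ with $\eps^l w_l$ or $\eps^l t^{1/3} \partial_x w_l$, where $j + l > N$.
Thus $\| \mc{R}^N \|_m \leq C_N \sigma^{ N + 1 }$, and
\[
t \partial_t X = t^{1/3} F_I^i \mc{A}^I \partial_i X + t^{1/3} X \ast \partial_x w^N + [ \mc{N}' ( w^N + X ) - \mc{N}' ( w^N ) ] + \mc{R}^N \text{.}
\]
As long as the chart exists and $\| X \|_m \leq 1$, the standard energy and commutator estimates give
\[
- t \partial_t \| X \|_m \leq b_m \| X \|_m + C_N \sigma^{ N + 1 } \text{.}
\]
The constant $b_m$ involves only the bounds for $\| w^N \|_{ m + 1 }$ and $\| X \|_m$, so \emph{it does not depend on $N$ or on the chart}.

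By Taylor's theorem, $\| X \|_m \lesssim \eps^{ N + 1 }$ at $t = t_1$.
Since $( N + 1 ) \eta > b_m$, Gronwall's inequality yields
\[
\| X \|_m \lesssim \eps^{ N + 1 } t^{ - b_m } + \eps^{ N + 1 } \int_t^{ t_1 } \Big( \frac{ t' }{t} \Big)^{ b_m } ( t' )^{ - ( N + 1 ) \eta } \, \frac{ d t' }{ t' } \lesssim \sigma^{ N + 1 } \text{,}
\]
with a constant independent of $\delta$.
Shrinking $\delta$, we get $\| X \|_m \leq \frac{1}{2}$.
A continuity argument and Lemma \ref{thm.cont} complete the proof.
\end{proof}

\subsection{The Bounce Zone}

Assume case (a) of Proposition \ref{thm.taylor}, and write
\[
h := \eps^p \text{,} \qquad n := n_p \text{,} \qquad T := h^{-3/2} t \text{.}
\]
In terms of this rescaled time, \eqref{eq.sys1} reads
\begin{equation}
\label{eq.sysT} T \partial_T w = \mc{N} (w) + h^{1/2} T^{1/3} F \ast \partial_x w \text{.}
\end{equation}

\begin{lemma} \label{thm.match}
For each $m \geq 4$, there is $T_1 > 0$ such that, as $\eps \searrow 0$, we have $w \rightarrow W^{ [ n (x) ] } (T)$ in $H^{ m - 1 } ( B_\varrho )$, locally uniformly in $T \geq T_1$.
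\end{lemma}

\begin{proof}
Apply Proposition \ref{thm.kasner} with $\eta := \frac{2}{ 3p }$ and a large $N \geq 2p$.
Then $\sigma^p = T^{-2/3}$, so the region $\sigma \leq \delta$ takes the form $T \geq T_1$.
Let $T$ range over a compact subset of $[ T_1, \infty )$, so that $t \simeq h^{3/2} \rightarrow 0$.
By \eqref{eq.w0} and \eqref{eq.taylor}, we have in $H^m ( B_\varrho )$ that
\[
w_0 \rightarrow w_\ast \text{,} \qquad \eps^p w_p \rightarrow \kappa n T^{-2/3} \mathbf{v} \text{,} \qquad \eps^j w_j \rightarrow 0 \quad ( 0 < j < 2p, \ j \neq p ) \text{.}
\]
The terms with $2p \leq j \leq N$ and the remainder \eqref{eq.kasner} are $O ( T^{-4/3} )$, uniformly in $\eps$ and $T \geq T_1$.

In particular, $w$ is bounded in $H^m$, and $\partial_T w$ is bounded in $H^{ m - 1 }$ by \eqref{eq.sysT}.
Every sequence $\eps \searrow 0$ thus has a subsequence along which $w$ converges in $H^{ m - 1 }$, locally uniformly in $T$.
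For each $x$, the limit $w^\infty$ satisfies
\[
T \partial_T w^\infty = \mc{N} ( w^\infty ) \text{,} \qquad w^\infty = w_\ast + \kappa n T^{-2/3} \mathbf{v} + O ( T^{-4/3} ) \text{.}
\]
By \eqref{eq.nut_exp}, the difference $Y := w^\infty - W^{ [ n (x) ] }$ is $O ( T^{-4/3} )$, and it solves
\[
T \partial_T Y = [ \mc{L} + O ( T^{-2/3} ) ] Y \text{.}
\]
All eigenvalues of $\mc{L}$ are at least $-1$, so a nonzero solution would satisfy $| Y | \gtrsim T^{-7/6}$ as $T \nearrow \infty$.
Hence $Y = 0$.
As the limit is unique, the whole family converges.
\end{proof}

Beyond $T_1$, we drop the normalization by powers of $t$, since the model solution extends to negative $T$ when $n \neq 0$.
Set
\[
\tilde{w} = ( \tilde{e}, \tilde{k}, \tilde{c} ) := ( h e, \, h^{3/2} k, \, h^{3/2} c ) \text{,} \qquad \tilde{W} ( T, x ) := ( e, k, c )^{ [ n (x) ] } (T) \text{.}
\]
For $T > 0$, we have $\tilde{w} = ( T^{-2/3} F, T^{-1} K, T^{-1} C )$.

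\begin{proposition} \label{thm.bounce}
Let $T_- > - \tau | n (q) |^{3/2}$, and take $\varrho$ so small that $T_- > - \tau | n |^{3/2}$ on $\bar{B}_\varrho$.
Then, for small $\eps > 0$, the chart extends to $[ h^{3/2} T_-, t_0 ] \times B_{ \varrho / 2 }$.
Moreover, $\tilde{w} \rightarrow \tilde{W}$ smoothly on compact subsets of $[ T_-, \infty ) \times B_{ \varrho / 2 }$.
\end{proposition}

\begin{proof}
Fix $m \geq 4$.
Lemma \ref{thm.match} covers $T \geq T_1$, and we may assume $T_- < T_1$.
The symmetric form of the equations is
\[
\partial_T \tilde{w} = \tilde{w} \ast \tilde{w} + h^{1/2} \tilde{e}_I^i \mc{A}^I \partial_i \tilde{w} \text{.}
\]
The function $\tilde{W}$ is smooth on $[ T_-, T_1 ] \times \bar{B}_\varrho$, and it solves this system up to an error $O ( h^{1/2} )$ in every $C^l$-norm.

We estimate $\tilde{X} := \tilde{w} - \tilde{W}$ in $H^{ m - 1 }$ on the balls of radius $\varrho - \Lambda' h^{1/2} ( T_1 - T )$.
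For $\Lambda'$ large, the lateral boundary is uniformly spacelike while $\| \tilde{X} \|_{ H^{ m - 1 } } \leq 1$.
The energy estimate on the bounded interval $[ T_-, T_1 ]$ then gives
\[
\| \tilde{X} (T) \|_{ H^{ m - 1 } } \lesssim \| \tilde{X} ( T_1 ) \|_{ H^{ m - 1 } } + h^{1/2} \text{.}
\]
The right-hand side tends to zero by Lemma \ref{thm.match}.
For small $\eps$, this closes the continuity argument, and Lemma \ref{thm.cont} extends the chart to $T = T_-$.
Since $m$ is arbitrary, all $x$-derivatives converge, and the $T$-derivatives then converge by the equations.
\end{proof}

\subsection{The Main Theorem}

We can now give the precise form of Theorem \ref{thm.intro_nl}.

\begin{theorem} \label{thm.main}
Suppose Assumption \ref{ass.main} holds, and let $\mc{U} \subseteq \mc{S}$ be a patch.
Then, one of the following is true:
\begin{itemize}
\item \emph{Bounce:} There are $p \in \N$, a function $0 \not\equiv n \in C^\infty ( \mc{U} )$ and a Gaussian chart with the following property, where $h := \eps^p$.
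Given $q \in \mc{U}$ and $T_- > - \tau | n (q) |^{3/2}$, there is a neighborhood $\mc{V}$ of $q$ such that the chart extends to $[ h^{3/2} T_-, t_0 ] \times \mc{V}$ for all small $\eps > 0$.
Furthermore, as $\eps \searrow 0$,
\begin{align}
\label{eq.main} h^{3/2} ( k, c ) ( h^{3/2} T, x ) &\rightarrow ( k, c )^{ [ n (x) ] } (T) \text{,} \\
\notag h^3 R_{ \alpha \beta \mu \nu } ( h^{3/2} T, x ) &\rightarrow R^{ [ n (x) ] }_{ \alpha \beta \mu \nu } (T) \text{,} \\
\notag h^6 \mc{I}_\eps ( h^{3/2} T, x ) &\rightarrow 12 [ \rho + i n (x) ]^{-6} \text{,}
\end{align}
smoothly on compact subsets of $[ T_-, \infty ) \times \mc{V}$.
Here, $R^{ [n] }$ is the curvature of \eqref{eq.nut} in its orthonormal frame, and $\rho$ is determined by \eqref{eq.T}.

\item \emph{Persistence:} Given $q \in \mc{U}$ and $N_0, l \in \N$, there are a neighborhood $\mc{V}$ of $q$ and a Gaussian chart that extends to $[ \eps^{ N_0 }, t_0 ] \times \mc{V}$ for all small $\eps > 0$, and on which
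\begin{equation}
\label{eq.persist} \| w - w_0 \|_{ C^l ( \mc{V} ) } + | \mc{I}_\eps / \mc{I}_0 - 1 | \lesssim \eps^{1/2} \text{.}
\end{equation}
\end{itemize}
In addition, $n_1 = \lim_{ r \searrow 0 } r \Psi$ exists locally uniformly and is smooth on $\mc{S}$.
If $n_1 \not\equiv 0$ on $\mc{U}$, then the first alternative holds with $p = 1$ and $n = n_1$.
\end{theorem}

\begin{proof}
In case (a) of Proposition \ref{thm.taylor}, the extension of the chart and the first limit in \eqref{eq.main} are given by Proposition \ref{thm.bounce}.
By \eqref{eq.curv},
\[
h^3 R = h^{1/2} \tilde{e} \ast \partial_x ( \tilde{k}, \tilde{c} ) + ( \tilde{k}, \tilde{c} ) \ast ( \tilde{k}, \tilde{c} ) \text{.}
\]
The first term tends to zero, and the second tends to the curvature of the homogeneous metric $g^{ [ n (x) ] }$.
The last limit in \eqref{eq.main} then follows from \eqref{eq.nut_I}.

In case (b), apply Proposition \ref{thm.kasner} with $m := l + 2$, $\eta := ( 2 N_0 )^{-1}$ and $N$ large.
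For $t \geq \eps^{ N_0 }$, we have $\sigma \leq \eps^{1/2}$, so that $\| w - w_0 \|_m \lesssim \eps^{1/2}$ for $t \leq t_1$.
On $[ t_1, t_0 ]$, the corresponding bound follows from smoothness in $\eps$.
Sobolev embedding, \eqref{eq.curv} and $t^4 \mc{I}_0 \simeq 1$ now give \eqref{eq.persist}.

The final statements follow from Lemma \ref{thm.n1} and the proof of Proposition \ref{thm.taylor}.
\end{proof}

\section{Instability from Horizon Radiation} \label{sec.app}

To connect the two halves of the paper, we use the following result from the linear theory; see \cite[equations (22)--(24)]{dotti}, and also \cite{price}.
For any smooth solution of the linearized vacuum equations on the Kruskal spacetime, the scalar \eqref{eq.Psi} has the form
\begin{equation}
\label{eq.dotti} \Psi = r^{-1} Y + \Psi_{ \mathrm{rad} } \text{.}
\end{equation}
Here, $Y$ is a fixed $\ell = 1$ harmonic that is proportional to the linearized angular momentum, and $\Psi_{ \mathrm{rad} }$ satisfies Assumption \ref{ass.rw} with $s = 2$.

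\begin{corollary} \label{thm.app}
Suppose Assumption \ref{ass.main} holds, and that $\Psi_{ \mathrm{rad} }$ has finite fluxes $\mc{F}_R$, $\mc{F}_L$.
Then:
\begin{itemize}
\item $n_1 = Y + A$, where $\hat{A} = \mf{m} a_R + \bar{ \mf{m} } a_L$.

\item $n_1 \equiv 0$ if and only if $Y = 0$ and $a_L = - ( \mf{m} / \bar{ \mf{m} } ) a_R$ for almost every $\omega$ and all $( \ell, m )$.
In particular, $n_1 \not\equiv 0$ whenever $\mc{F}_R \neq \mc{F}_L$.

\item If $n_1 (q) \neq 0$, then for all small $\eps > 0$, the Kretschmann scalar of $g_\eps$ changes sign at least three times along the geodesic $\{ x = q \}$ of the chart in Theorem \ref{thm.main}.
\end{itemize}
\end{corollary}

\begin{proof}
Since $r \Psi \rightarrow n_1$ locally uniformly, the first statement follows from \eqref{eq.dotti} and Theorem \ref{thm.scat}, one spherical harmonic at a time.
The second then follows from \eqref{eq.mult} and \eqref{eq.flux}.
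For the third, note that
\[
\operatorname{Re} ( \rho + i n )^{-6} = ( \rho^2 + n^2 )^{-3} \cos \big( 6 \arctan ( | n | / \rho ) \big) \text{,}
\]
which changes sign where $\arctan ( | n | / \rho )$ equals $\frac{ \pi }{12}$, $\frac{ \pi }{4}$ or $\frac{ 5 \pi }{12}$.
We apply \eqref{eq.main}, with $T_-$ the time corresponding to $\rho = \frac{1}{10} | n_1 (q) |$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thm.intro_cor}]
Say the linearized data are supported in the right exterior.
By finite speed of propagation, $\Psi$ vanishes near the left future horizon, including the bifurcation sphere.
Hence, $Y = 0$ and $\mc{F}_L = 0$.
For $\ell \geq 2$, the Regge--Wheeler potential is positive in the exterior, so $\mc{F}_R$ is finite by conservation of energy.
It is nonzero, because $\Psi$ vanishes at the bifurcation sphere but not on the whole right horizon.
Therefore, by \eqref{eq.flux},
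\[
\| n_1 \|_{ \mc{X}^{ 1/2, 2 } }^2 \simeq \mc{F}_R > 0 \text{,}
\]
and the conclusion follows from Corollary \ref{thm.app}.
\end{proof}

\begin{remark}
By Corollary \ref{thm.app}, odd-parity radiation can avoid the bounce at the scale $r \sim \eps$ only if the two exterior regions send in waves of equal strength at every frequency, with a prescribed relative phase.
\end{remark}

\end{document}
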